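\documentclass[aps,prd,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Theorem}[2]{\medskip\noindent{\bf #1. \ }{\sl #2}\medskip}
\newcommand{\Proof}{\noindent{\it Proof.} }
\def\eps{\varepsilon}
\def\d{\partial}
\def\Ric{\mathop{\rm Ric}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\dv{\mathop{\rm div}\nolimits}
\def\hg{\hat g}
\def\bg{\bar g}
\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}}
\def\cL{{\cal L}}
\def\cP{{\cal P}}
\def\cN{{\cal N}}
\def\cR{{\cal R}}
\def\Lie{\mbox{\it\pounds}}

\begin{document}

\title{On brane-world black holes with a complete vacuum bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The trace of the 4D gravity equations on a Randall--Sundrum brane admits a
class of static, spherically symmetric black hole (BH) metrics with one
arbitrary function. The embedding theorems continue these metrics only into
a neighbourhood of the brane. We prove that the class contains metrics which
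extend to a complete 5D vacuum bulk. Such a BH exists for every sufficiently
large surface gravity, that is, when the horizon radius $r_h$ is small
compared with the anti-de Sitter radius $\ell$. Its horizon is regular and
has compact sections. The bulk curvature invariants are bounded and tend to
their anti-de Sitter values in all directions. The brane is asymptotically
flat, with post-Newtonian parameter $\gamma=1$ and mass
$m=[3\pi/8+o(1)]\,r_h^2/\ell$. The result persists with weak brane matter
described by two arbitrary functions. Localized vacuum BHs in this model were
previously supported by numerical and formal perturbative calculations.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

In the second Randall--Sundrum model (RS2) \cite{RS}, our world is a brane of
positive tension bounding two mirror copies of a 5D bulk. Without matter, and
with the 4D cosmological constant tuned to zero, the equations are
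\begin{equation}\label{RS2}
 \Ric(g)=-\frac{4}{\ell^2}\,g\quad\mbox{in the bulk},\qquad
 K_{\mu\nu}=-\frac1\ell\,g_{\mu\nu}\quad\mbox{on the brane},
\end{equation}
where $K=\frac12\Lie_n g$ and the unit normal $n$ points into the bulk. By
the Gauss equation, the brane has zero scalar curvature \cite{SMS}. For
\begin{equation}\label{ds4}
 ds^2=-A(r)\,dt^2+\frac{dr^2}{B(r)}+r^2d\Omega_2^2
\end{equation}
this condition reads
\begin{equation}\label{master}
 A(rA_r+4A)\,(rB)_r+[r(2AA_{rr}-A_r^2)+3AA_r]\,rB=4A^2 .
\end{equation}

Bronnikov, Dehnen and Melnikov \cite{BDM} used Eq.~(\ref{master}) to obtain a
general class of black hole (BH) metrics, which includes those of
Refs.~\cite{DMPR,CFM}. Their Algorithm (BH1) starts, in the generic case,
from a function $A$ with a simple zero and $4A+rA_r>0$. It gives a BH with a
simple horizon for each positive value of an integration constant $C$. The
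bulk is then supplied by the Campbell--Magaard theorem, which is local. It
remained open whether any BH of this class has a bulk free of naked
singularities. The natural bulk for the Schwarzschild metric, the black
string, has unbounded curvature far from the brane \cite{CHR}.

This question has a long history. Exact localized BHs are known on a
2-brane \cite{EHM}, and on a 3-brane if the bulk contains suitably chosen
matter \cite{matter}. Formal expansions for small BHs were studied in
Refs.~\cite{Karasik,Kodama}. Small BHs were found numerically by Kudoh,
Tanaka and Nakamura \cite{KTN}, but later computations led to the suggestion
that even these do not exist \cite{Yoshino}. The strongest results so far are
numerical: Figueras and Wiseman \cite{FW} obtained solutions with
$0.07\le r_h/\ell\le20$, and large BHs were found independently in
Ref.~\cite{ACPY}. To our knowledge, existence has not been proved for any
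value of $r_h/\ell$.

We prove it here for small $r_h/\ell$. We show that Eqs.~(\ref{RS2}) have BH
solutions with a complete bulk, that their brane metrics are of the type
(BH1), and that at large $r$
\begin{equation}\label{asym}
 A=1-\frac{2m}{r}+O(r^{-5/4}),\qquad B=1-\frac{2m}{r}+O(r^{-5/4}),\qquad
 m=\Bigl[\frac{3\pi}{8}+o(1)\Bigr]\frac{r_h^2}{\ell},
\end{equation}
where $o(1)$ refers to the limit $r_h/\ell\to0$.

The solution is obtained by gluing half of a 5D Schwarzschild BH into the RS2
vacuum. The general scheme is standard in geometric analysis: one inverts two
model operators, joins the inverses and applies the contraction principle.
LeFloch and Rozoy \cite{LR} recently used it for static 4D BHs with
$\Lambda>0$, where the static region is compact. Two further difficulties
arise in RS2. First, the exterior is noncompact, and gravity in it changes
from five- to four-dimensional. Second, as noted in Ref.~\cite{FW}, the
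maximum principle does not show that a solution of the gauge-fixed equations
solves the Einstein equations. We resolve both by a gauge in which the
linearized RS2 equations are triangular and the gauge vector is controlled by
a Hardy inequality.

Sec.~\ref{s2} sets up the boundary value problem. In Sec.~\ref{s3} we solve
the linear problems near the horizon and far from it, and prove the existence
theorem. Sec.~\ref{s4} describes the brane metric and adds matter.
Sec.~\ref{s5} contains concluding remarks.

We write $X\lesssim Y$ if $X\le cY$ with a constant independent of
$r_h/\ell$, and $X\asymp Y$ if also $Y\lesssim X$. We use the standard
Schauder estimates and regularity theory for elliptic boundary value problems
\cite{GT,ADN}.

\section{The boundary value problem}\label{s2}

\subsection{Reference metric and gauge}

Let $\kappa$ be the surface gravity. We choose units with $\kappa=1$ and put
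$\eps=1/(\kappa\ell)$. We work with the Euclidean time $\tau=it$, of period
$2\pi$. Half of the 5D Schwarzschild solution is
\begin{equation}\label{gS}
 g_S=f\,d\tau^2+\frac{d\rho^2}{f}+\rho^2(d\chi^2+\sin^2\!\chi\,d\Omega_2^2),
 \qquad f=1-\rho^{-2},\quad \rho\ge1,\quad 0\le\chi\le\pi/2 .
\end{equation}
It is smooth on $M=\R^2\times\Sp^3_+$, and the horizon $\rho=1$ is the origin
of $\R^2$. Let $z=\rho\cos\chi$ and $x\in\R^3$, $|x|=\rho\sin\chi$, be the
associated Cartesian coordinates. The brane $\d M$ is $z=0$, and Greek
indices refer to directions along it. All tensors are assumed invariant under
$O(2)\times O(3)$, where $O(2)$ shifts and reverses $\tau$. Thus all metrics
are static and spherically symmetric.

Fix a smooth nonincreasing function $\theta$, equal to 1 on $[0,1]$ and to 0
on $[2,\infty)$, and put
\begin{equation}
 \rho_0=\eps^{-1/2},\qquad Z=1+\eps z,\qquad w=\eps/Z,\qquad
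 \delta=3/4,\qquad \eta=\rho_0^{\delta-2}=\eps^{5/8}.
\end{equation}
The reference metric $\bg$ is (\ref{gS}) with $f$ replaced by
$\bar f=1-\theta(\rho/\rho_0)\rho^{-2}$. In the zone $\rho\ge2\rho_0$ it is
flat, and $Z^{-2}\bg$ is the RS2 vacuum there.

We seek $g=Z^{-2}\hg$ with $\hg=\bg+h$. In the nonlinear equations, $\nabla$
and $\Delta$ refer to $\hg$ and barred quantities to $\bg$. With
$\lambda=|\nabla z|$, Eqs.~(\ref{RS2}) become
\begin{align}
 E&:=\Ric(\hg)+3w\nabla^2z+[\,w\Delta z-4w^2(\lambda^2-1)]\,\hg=0,\label{E}\\
 {\cal B}_{\mu\nu}&:=2\hat K_{\mu\nu}-2\eps(\lambda-1)\hg_{\mu\nu}=0
 \quad\mbox{on }\d M .\label{B1}
\end{align}
Define the gauge vector
\begin{equation}\label{V}
 V^a=-\hg^{bc}(\hat\Gamma^a_{bc}-\bar\Gamma^a_{bc})
 -w\,[\,3(\nabla^az-\bar\nabla^az)+(\lambda^2-\bar\lambda^2)\bar\nabla^az\,],
 \qquad v=V^a\d_az .
\end{equation}
Its first term is DeTurck's \cite{DT}. Instead of (\ref{E}) we solve the
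elliptic equation
\begin{equation}\label{red}
 {\cal E}:=E+\tfrac12\Lie_V\hg-wv\,\hg=0 .
\end{equation}
On $\d M$ we impose (\ref{B1}), $h_{z\mu}=0$ and $v=0$, following the pattern
of Refs.~\cite{FW,FLW}. The condition $h_{z\mu}=0$ will be built into the
space of unknowns. The problem is then
\begin{equation}
 \cP(h):=(-2{\cal E},\ {\cal B}_{\mu\nu},\ \tr{\cal B}-2v)=0 .
\end{equation}
We write $\cP(h)=\cP(0)+\cL h+\cN(h)$, where $\cL$ is the linearization.

\subsection{The two model operators}

For $\eps=0$ and $\bg=g_S$, the boundary is totally geodesic and $\cL$
becomes
\begin{equation}\label{LS}
 \cL_Sh=(\Delta h+2\mathring Rh,\ \nabla_nh_{\mu\nu},\ \nabla_nh_{nn}),
 \qquad(\mathring Rh)_{ab}=R_{acbd}h^{cd},
\end{equation}
with all operators taken in the metric $g_S$.

Where $\bg$ is flat, $v=\Delta z-4w(\lambda^2-1)$, so that
${\cal E}=\Ric(\hg)+3w\nabla^2z+\frac12\Lie_V\hg$. To first order in $h$, the
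Ricci tensor and the DeTurck term together give $-\frac12\Delta h_{ab}$. We
also have
$\nabla_a\nabla_bz=-\frac12(\d_ah_{bz}+\d_bh_{az}-\d_zh_{ab})$, and the
remaining part of $V_a$ is $w(3h_{az}+\delta_{az}h_{zz})$. Since
$\d_zw=-w^2$, the equation $\cL h=(F,b)$ takes the form
\begin{align}
 (\Delta-5w\d_z+8w^2)h_{zz}&=F_{zz}, &
   (\d_z-4\eps)h_{zz}\big|_{z=0}&=b_{zz},\label{Lzz}\\
 (\Delta-3w\d_z+3w^2)h_{z\mu}&=F_{z\mu}+w\,\d_\mu h_{zz}, &
   h_{z\mu}\big|_{z=0}&=0,\label{Lzm}\\
 (\Delta-3w\d_z)h_{\mu\nu}&=F_{\mu\nu}, &
   \d_zh_{\mu\nu}\big|_{z=0}&=b_{\mu\nu}-\eps h_{zz}\delta_{\mu\nu},\label{Lmn}
\end{align}
where $\Delta$ is the flat Laplacian in $(x,z)$. These scalar problems can be
solved one after another. We denote this operator, taken on the whole
half-space $z\ge0$, by $\cL_0$.

\subsection{Norms}

The local length scale of the problem and its ratio to $\rho$ are
\begin{equation}
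 d=\min(\rho,\,1/w),\qquad q=d/\rho .
\end{equation}
Thus $w\le1/(q\rho)$ and $1/\rho\le q\le1$ on $M$, and $q=1$ for
$\rho\le1/\eps$. Fix $0<\alpha<1$. Let $|T|_k$ be the $C^{k,\alpha}$ norm of
$T$ on the $\bg$-ball of radius $d/10$ about a given point, with lengths
measured in units of $d$. For $\rho\ge2$ the $\tau$ circle is unwrapped in
this definition. Write $h_z=h(\bar\nabla z,\cdot)$, and let $\bar\nabla_z$ be
the derivative along $\bar\nabla z$. We set
\begin{align}
 \|h\|_X&=\sup_M\rho^\delta\Bigl(|h|+\rho|\bar\nabla h|
  +\rho^2|\bar\nabla^2h|_0+q^{-1}\rho|\bar\nabla_zh|_1
  +q^{-5/2}|h_z|_2\Bigr),\label{X}\\
 \|(F,b)\|_Y&=\sup_Mq^{-1/2}\rho^{2+\delta}|F|_0
  +\sup_{\d M}d^{-1}q^{-1/2}\rho^{2+\delta}|b|_1 .\label{Y}
\end{align}
The corresponding Banach spaces are $X$ (with $h_{z\mu}=0$ on $\d M$) and $Y$.

\Theorem{Lemma 1}{One has $\|\cP(0)\|_Y\lesssim\eta$. For $h,h'$ in a fixed
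small ball of $X$,
\[
 \|\cN(h)-\cN(h')\|_Y\lesssim(\|h\|_X+\|h'\|_X)\,\|h-h'\|_X .
\]}

\Proof For $h=0$ we have $V=0$, and $\bar K=0$, $\bar\lambda=1$ on $\d M$.
So the boundary components of $\cP(0)$ vanish. The bulk component is
supported in $\rho\le2\rho_0$. There $\bar\nabla^2z=O(\rho^{-3})$ and
$\bar\lambda^2-1=O(\rho^{-2})$, while $\Ric(\bg)=O(\rho_0^{-4})$ is supported
in $\rho\ge\rho_0$. Hence
$\|\cP(0)\|_Y\lesssim\rho_0^{\delta-2}+\eps+\eps^2\rho_0^\delta\lesssim\eta$.

In the flat zone $\hg^{az}-\delta^{az}=-\hg^{ab}h_{bz}$. Therefore, up to
factors which are smooth functions of $h$, the nonlinear terms are
\begin{align*}
 &h\,\d^2h,\quad \d h\,\d h,\quad w\,h_z\d h,\quad w\,h\,\d h_z,\quad
   w^2h\,h_z &&\mbox{in the bulk},\\
 &h\,\d_zh,\quad h\,\d h_z,\quad\eps\,h\,h_z&&\mbox{on }\d M .
\end{align*}
By (\ref{X}) and $w\le1/(q\rho)$, the bulk terms are
$\lesssim\rho^{-2-2\delta}\|h\|_X^2$ in $|\cdot|_0$. The boundary terms are
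$\lesssim d\,\rho^{-2-2\delta}\|h\|_X^2$ in $|\cdot|_1$. For
$\rho\le2\rho_0$ the same bounds follow by counting dimensions, since $q=1$
and $w\le1/\rho$. Finally, $\rho^{-\delta}\le q^{1/2}$. Differences are
estimated in the same way, one factor at a time. $\Box$

\section{Black hole construction}\label{s3}

\subsection{The linear problem near the horizon}

In this subsection the metric is $g_S$, and the norms are taken with
$d=\rho$, $q=1$. Results related to the next lemma have been obtained by mode
analysis \cite{KI,CDK,LR}. We give a direct proof.

\Theorem{Lemma 2}{The operator $\cL_S:X\to Y$ has a bounded inverse $G_S$.}

\Proof {\it Index.} We have
$\Delta\rho^{-\delta}=-\delta(2-\delta)\rho^{-2-\delta}-\delta^2\rho^{-4-\delta}$.
So for a small fixed $c_0>0$,
\begin{equation}\label{near}
 \Phi_*=\rho^{-\delta}(1-c_0z/\rho)\quad\mbox{satisfies}\quad
 -\Delta\Phi_*\gtrsim\rho^{-2-\delta},\qquad
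 -\d_n\Phi_*\big|_{\d M}\gtrsim\rho^{-1-\delta}.
\end{equation}
First omit the term $2\mathring Rh$. Solve the problem on $\rho<L$, with
$h=0$ at $\rho=L$, by minimizing the energy. Kato's inequality gives
$\Delta|h|\ge-|F|$ and $\d_n|h|\ge-|b|$, hence
$|h|\lesssim\Phi_*\|(F,b)\|_Y$. Letting $L\to\infty$ and using the Schauder
estimates, we obtain a solution in $X$. It is unique by the maximum
principle. Since $\mathring R=O(\rho^{-4})$ is a compact perturbation,
$\cL_S$ has index zero. It remains to show that its kernel is trivial.

{\it Reduction.} An element $h$ of the kernel extends by the reflection
$z\to-z$ to a smooth solution on $\R^2\times\Sp^3$. As $g_S$ is Ricci-flat,
$\Delta\tr h=0$ and $\Delta\dv h=0$. Both quantities decay, so both vanish.
Thus $h$ solves the linearized vacuum equations. Also
$-\Delta|h|\lesssim\rho^{-4-\delta}$, and comparison with $\rho^{-3/2}$ gives
$h=O(\rho^{-3/2})$, $\nabla h=O(\rho^{-5/2})$. This justifies the
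integrations by parts below.

Use an orthonormal frame, with $i,j$ tangent to $\Sp^3$, and put
\[
 a_1=h_{\tau\tau},\quad a_2=h_{\rho\rho},\quad u_i=h_{\rho i},\quad
 c=\tfrac13h_{ii},\qquad\mbox{so that}\quad a_1+a_2=-3c .
\]
The $SO(4)$ average of $h$ and the remainder both lie in the kernel. We treat
them separately.

{\it The averaged part.} By the linearized Birkhoff theorem, on $\rho>1$ the
tensor $h$ is a sum of three terms: the Lie derivative of $g_S$ along
$\frac12\rho c\,\d_\rho$, a change of mass, and a rescaling of $\tau$. Hence,
with constants $c_1$ and $c_2$,
\[
 a_1=\frac{c-c_1}{\rho^2-1}+c_2,\qquad
 a_2=(\rho c)_\rho-\frac{c-c_1}{\rho^2-1}.
\]
Decay gives $c_2=0$, and boundedness gives $c(1)=c_1$. The trace condition
becomes $(\rho c)_\rho+3c=0$, so $c=c_1\rho^{-4}$. Then $a_1(1)=-2c_1$ and
$a_2(1)=-c_1$. Smoothness at the horizon requires $a_1(1)=a_2(1)$, so $h=0$.

{\it The remainder.} Now $c$ has zero mean on each $\Sp^3$ and is even under
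the antipodal map. It contains only harmonics of degree $\ge2$, so
\begin{equation}\label{P8}
 \int_{\Sp^3}|Dc|^2\ge8\int_{\Sp^3}c^2 ,
\end{equation}
where $D$ is the derivative on the unit sphere. The sectional curvatures in
the planes $(\tau\rho)$, $(\tau i)$, $(\rho i)$, $(ij)$ are $3,-1,-1,1$ times
$\rho^{-4}$. Therefore
\begin{equation}\label{Rhh}
 \rho^4\langle\mathring Rh,h\rangle
 =6a_1a_2-6c(a_1+a_2)+9c^2-h_{ij}h_{ij}+2|u|^2\le\tfrac{75}{2}c^2+2|u|^2 .
\end{equation}
The frame is parallel along radial lines, and
\[
 \rho\,\nabla_ih_{jj}=-\rho\,(\nabla_ih_{\tau\tau}+\nabla_ih_{\rho\rho})
 =3D_ic+2\sqrt f\,u_i .
\]
By the Cauchy inequality,
\begin{equation}\label{grad}
 |\nabla h|^2\ge f\bigl(\tfrac{15}2c_\rho^2+2|u_\rho|^2\bigr)
 +\frac{5}{6\rho^2}\,|3Dc+2\sqrt f\,u|^2 .
\end{equation}
For the radial terms we use
$\int_1^\infty f\phi_\rho^2\rho^3d\rho\ge4\int_1^\infty\phi^2\rho^{-1}d\rho$,
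which follows from
\[
 f\rho^3(\phi_\rho+2\phi/\rho)^2
 =f\rho^3\phi_\rho^2-4\phi^2/\rho+(2f\rho^2\phi^2)_\rho .
\]
For the last term of (\ref{grad}) we use
$|P+Q|^2\ge\vartheta|P|^2-\vartheta(1-\vartheta)^{-1}|Q|^2$ with
$\vartheta=4/(5\rho^2)$. Since $f\le1-\vartheta$, that term is at least
$\rho^{-4}(6|Dc|^2-\frac83|u|^2)$. Together with (\ref{P8}) and (\ref{Rhh}),
this gives
\[
 0=\int\bigl(|\nabla h|^2-2\langle\mathring Rh,h\rangle\bigr)
 \ge\int\rho^{-4}\bigl[(30+48-75)c^2+(8-\tfrac83-4)|u|^2\bigr].
\]
Hence $c=0$ and $u=0$. Then $\langle\mathring Rh,h\rangle\le0$, so
$\nabla h=0$ and $h=0$. $\Box$

\subsection{The linear problem far from the horizon}

Here the norms (\ref{X}), (\ref{Y}) are taken on the flat half-space with the
origin removed.

\Theorem{Lemma 3}{On data vanishing near the origin, $\cL_0$ has a linear
right inverse $G_0$ with $\|G_0y\|_X\lesssim\|y\|_Y$.}

\Proof The weights are homogeneous, so we may rescale to $\eps=1$. Let
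$\|y\|_Y=1$. Denote the operators on the left of (\ref{Lzz}), (\ref{Lzm}),
(\ref{Lmn}) by $P_2$, $P_1$, $P_0$, respectively.

{\it Barriers.} Let $s^2=|x|^2+Z^2$ and $\sigma=Z^2/s^2$. Direct
differentiation gives
\[
 \Bigl(\Delta-\frac aZ\d_z+\frac c{Z^2}\Bigr)\frac{Z^p}{s^k}
 =\bigl[p(p-1-a)+c+k(k-2-2p+a)\sigma\bigr]\frac{Z^{p-2}}{s^k}.
\]
We take
\[
 \Phi_0=s^{-\delta}(1+\sigma/3),\qquad\Phi_1=s^{-\delta}\sigma^{5/4},\qquad
 \Phi_2=s^{-\delta}(\sigma^{5/4}+N\sigma^2).
\]
With $\delta=3/4$ we find
\begin{align*}
 -s^{2+\delta}P_0\Phi_0&=\tfrac1{48}+\tfrac{11}{48}\sigma,\\
 -s^{2+\delta}P_1\Phi_1&=\sigma^{1/4}\bigl(\tfrac34+\tfrac{39}{16}\sigma\bigr),\\
 -s^{2+\delta}P_2\Phi_2&=\sigma^{1/4}\bigl(\tfrac34-\tfrac{65}{16}\sigma\bigr)
   +\tfrac{19}{16}N\sigma^2 .
\end{align*}
The last expression is $\gtrsim\sigma^{1/4}$ for a large fixed $N$. At $z=0$,
\[
 -\d_z\Phi_0\ge s^{-2-\delta}/12,\qquad
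 -(\d_z-4)\Phi_2\ge\tfrac32s^{-\delta}\sigma^{5/4}.
\]
Away from the origin, $s\asymp\rho$ and $\sigma\asymp q^2$. Near the origin
the lower-order terms of $P_i$ are negligible, and the function $\Phi_*$ of
(\ref{near}) is a barrier for all three problems. Cut $\Phi_*$ off outside a
small ball, and add a multiple of $\Phi_i$ large enough to absorb the cutoff
errors. We obtain positive functions $\Psi_i$ with
\begin{equation}\label{Psi}
 \Psi_0\asymp\rho^{-\delta},\qquad\Psi_1\asymp\Psi_2\asymp q^{5/2}\rho^{-\delta},
 \qquad-P_i\Psi_i\gtrsim q^{1/2}\rho^{-2-\delta}.
\end{equation}
At $z=0$, both $-\d_z\Psi_0$ and $-(\d_z-4)\Psi_2$ are
$\gtrsim d\,q^{1/2}\rho^{-2-\delta}$.

Since a positive strict supersolution exists, each problem obeys the maximum
principle. Solve it on expanding half-balls, with zero data on the curved
part of the boundary. For data of a fixed sign the solutions are monotone in
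the radius and bounded by a multiple of $\Psi_i$. Their limit defines a
linear solution operator.

For (\ref{Lzz}), the Schauder estimates now give
$|h_{zz}|_2\lesssim q^{5/2}\rho^{-\delta}$. So the terms with $h_{zz}$ in
(\ref{Lzm}) and (\ref{Lmn}) are bounded in $Y$. It follows that
$|h_{z\mu}|_2\lesssim q^{5/2}\rho^{-\delta}$ and
$|h_{\mu\nu}|_2\lesssim\rho^{-\delta}$. This proves all bounds in (\ref{X}),
except those on derivatives of $h_{\mu\nu}$ at points where $q$ is small.

{\it An estimate for homogeneous solutions.} Fix such a point $p$, so that
$d=Z_p\ll\rho_p$, and let $Q_L=\{|x-x_p|<L,\ 1\le Z<L\}$ with $L\ge4Z_p$.
Suppose that $P_0\phi=0$ and $|\phi|\le1$ in $Q_L$, and $\phi_z=0$ at $z=0$.
We claim that at $p$
\begin{equation}\label{hom}
 |\d\phi|\lesssim L^{-1},\qquad|\d^2\phi|_0\lesssim L^{-2},\qquad
 |\phi_z|_1\lesssim Z_pL^{-2}.
\end{equation}
We adapt the reflection argument of Ref.~\cite{GT}, Sec.~3.4. Take
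$(x_*,Z_*)\in Q_{3L/4}$ and write $x-x_*=(\xi,x')$ with $x'\in\R^2$. On the
set $0<\xi<L/10$, $|x'|<L/10$, $1\le Z<L$, consider
\[
 \psi=L^{-2}\bigl[\,|x'|^2+L^{-2}(Z^2-Z_*^2)^2+7\xi(2L-\xi)\bigr]\ge0 .
\]
Here $L^2P_0\psi=4+8Z_*^2/L^2-14<0$, and $\psi_z\le0$ at $z=0$. Also
$\psi\gtrsim1$ on the faces $\xi=L/10$, $|x'|=L/10$ and $Z=L$. The part of
$\phi$ which is odd in $\xi$ vanishes at $\xi=0$, so it is bounded by a
multiple of $\psi$. Setting $x'=0$, $Z=Z_*$ and letting $\xi\to0$, we get
$|\d_x\phi|\lesssim L^{-1}$ in $Q_{3L/4}$. The same argument applied to
$\d_x\phi$ gives $|\d_x^2\phi|\lesssim L^{-2}$ in $Q_{9L/16}$.

Next integrate $(Z^{-3}\phi_z)_z=-Z^{-3}\Delta_x\phi$ downwards from $Z=L/2$,
where $|\phi_z|\lesssim L^{-1}$ by the interior estimate. This gives
$|\phi_z|\lesssim ZL^{-2}$ in $Q_{L/2}$. Hence
$\phi-\phi(p)-\d_x\phi(p)\cdot(x-x_p)$ is $O(Z_p^2L^{-2})$ in $Q_{2Z_p}$. It
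solves the same homogeneous problem, so the Schauder estimate yields
(\ref{hom}).

{\it Summation over scales.} By a smooth partition of unity, split the data
of (\ref{Lmn}) into
\begin{itemize}\itemsep0pt
\item a piece supported in $Q_{8Z_p}$, to which we assign $L=2Z_p$;
\item pieces supported in $Q_{4L}\setminus Q_L$, for $L=4Z_p,8Z_p,\ldots$, up
 to the last such value $L_*\le\rho_p/20$;
\item a remainder vanishing in $Q_{L_*}$.
\end{itemize}
The data of a piece with scale $L$ are
$\lesssim M_L:=(L/\rho_p)^{1/2}\rho_p^{-2-\delta}$. Compare the corresponding
solution with $M_LL^{2+\delta}\Phi_0$, translated in $x$ so that its centre
is at distance $10L$ from $x_p$. Then $s\asymp L$ on $Q_{4L}$, so the
solution is $\lesssim M_LL^2$ there. The solution for the remainder is
$\lesssim\rho_p^{-\delta}\asymp M_{L_*}L_*^2$ in $Q_{L_*}$, by (\ref{Psi}).

Apply the Schauder estimate to the first piece and (\ref{hom}) to all the
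others. The sums over $L$ are geometric, and at $p$ we obtain
\[
 |\d h_{\mu\nu}|\lesssim\sum M_LL\lesssim\rho_p^{-1-\delta},\qquad
 |\d^2h_{\mu\nu}|_0+Z_p^{-1}|\d_zh_{\mu\nu}|_1\lesssim\sum M_L
 \lesssim\rho_p^{-2-\delta}.
\]
These are the remaining bounds. All steps respect the symmetry. $\Box$

\subsection{Definition and existence theorem}\label{3.3}

\Theorem{Definition}{A complete brane-world BH is a smooth,
$O(2)\times O(3)$-invariant Riemannian metric $g$ on $M$ such that (a) it
solves Eqs.~(\ref{RS2}); (b) $M$ is complete as a metric space; (c) the
sectional curvatures are bounded and tend to $-1/\ell^2$ as
$\rho\to\infty$, uniformly in all directions; (d) the brane is asymptotically
flat, with $g_{\tau\tau}\to1$.}

Setting $\tau=it$ gives the static exterior region. Smoothness at $\rho=1$
means that it is bounded by a regular Killing horizon, whose surface gravity
is $2\pi$ divided by the period of $\tau$. The horizon sections are
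hemispheres, or 3-spheres when both copies of the bulk are included.

\Theorem{Theorem 1}{There is $\eps_0>0$ such that a complete brane-world BH
with surface gravity $\kappa$ exists whenever $\eps=1/(\kappa\ell)<\eps_0$.
In units with $\kappa=1$, it has the form $g=Z^{-2}(\bg+h)$ with
$\|h\|_X\lesssim\eps^{5/8}$.}

\Proof {\it Step 1: a right inverse of $\cL$.} Choose functions
$\zeta_1,\zeta_2$ of $\ln\rho/\ln\rho_0$ as follows. Let $\zeta_1=1$ for
$\rho\le2\rho_0$ and $\zeta_1=0$ for $\rho\ge\rho_0^{3/2}$. Let $\zeta_2=0$
for $\rho\le\rho_0^{1/2}$ and $\zeta_2=1$ for $\rho\ge\rho_0$. With
$\theta=\theta(\rho/\rho_0)$, put
\[
 \tilde Gy=\zeta_1G_S(\theta y)+\zeta_2G_0((1-\theta)y).
\]
Since $q=1$ for $\rho\le\rho_0^{3/2}$, Lemmas 2 and 3 show that
$\tilde G:Y\to X$ is uniformly bounded. There are three contributions to
$\cL\tilde G-1$, all supported where $q=1$:
\begin{itemize}\itemsep0pt
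\item the commutators with $\zeta_1$ and $\zeta_2$, of norm $O(1/\ln\rho_0)$;
\item $\cL-\cL_S$ on the support of $\zeta_1$, of norm
 $O(\rho_0^{-2}+\eps\rho_0^{3/2})$;
\item $\cL-\cL_0$ on the support of $\zeta_2$, which vanishes for
 $\rho\ge2\rho_0$ and has norm $O(\rho_0^{-1})$.
\end{itemize}
All of them tend to zero with $\eps$. Hence
$G=\tilde G(\cL\tilde G)^{-1}$ is a uniformly bounded right inverse of $\cL$.

{\it Step 2: the reduced equations.} By Lemma 1, for small $\eps$ the map
$y\mapsto-\cP(0)-\cN(Gy)$ is a contraction of a ball of radius $O(\eta)$ in
$Y$. Its fixed point gives $h=Gy$ with $\cP(h)=0$ and $\|h\|_X\lesssim\eta$.
The principal part of the problem is a small perturbation of decoupled
Dirichlet and Neumann problems. So $h$ is smooth up to the boundary.

{\it Step 3: an equation for $V$.} We must show that $V=0$. From now on the
metric is $\hg$. Let $S=\frac12\Lie_V\hg$. By (\ref{red}), $E=-S+wv\hg$, so
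\[
 T:=E-\tfrac12(\tr E)\hg=-S+\tfrac12(\dv V-3wv)\hg .
\]
Since $E=\Ric(g)+4\eps^2g$, the Bianchi identity for $g$ applies. In terms of
$\hg$ it reads $\dv T-3wT(\nabla z)+w(\tr T)\,dz=0$. Insert
\[
 2\dv S=\Delta V+\nabla\dv V+\Ric(V),\qquad
 2S(\nabla z)=\nabla_{\nabla z}V+\nabla v-\nabla^2z(V).
\]
The terms with $\dv V$ and $\nabla v$ cancel, and we are left with
\begin{equation}\label{Veq}
 \Delta V-3w\nabla_{\nabla z}V+\cR(V)+3w^2v\,\nabla z=0,\qquad
 \cR:=\Ric(\hg)+3w\nabla^2z .
\end{equation}
On $\d M$, the junction condition and the Codazzi equation give
$E_{n\mu}=0$, hence $S_{n\mu}=0$. As $v=0$, the vector $V$ is tangent to
$\d M$, so $\langle\nabla_nV,V\rangle=\hat K(V,V)$.

Let $d\mu=Z^{-3}d{\rm vol}_{\hg}$ and $I=\int|\nabla V|^2d\mu$. By (\ref{X}),
$V=O(\rho^{-1-\delta})$ and $\nabla V=O(\rho^{-2-\delta})$. So $I$ is finite,
and no integration by parts below has a contribution from infinity.
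Multiplying (\ref{Veq}) by $V$, we get
\begin{equation}\label{energy}
 I=3\int w^2v^2d\mu+\int\cR(V,V)\,d\mu-\int_{\d M}\hat K(V,V).
\end{equation}
The bound $\|h\|_X\lesssim\eta$ and the estimates on $\bg$ in Lemma 1 give,
uniformly on $M$ as $\eps\to0$,
\begin{equation}\label{small}
 \rho^2\bigl(|\cR|+w|\nabla^2z|+w^2|\lambda^2-1|\bigr)
 +\rho w|\lambda^2-1|=o(1).
\end{equation}

{\it Step 4: $V$ vanishes.} First we show that
\begin{equation}\label{H1}
 \int\rho^{-2}|V|^2d\mu\lesssim I .
\end{equation}
The flat divergence of $Z^{-3}x/\rho^2$ is at least $Z^{-3}\rho^{-2}$.
Integrate the flat divergence of $|V|^2Z^{-3}x/\rho^2$ over $\rho\ge2$. There
is no flux through $\d M$, and the outward flux at $\rho=2$ is nonpositive.
The Cauchy and Kato inequalities then give (\ref{H1}) for the region
$\rho\ge2$. The Poincar\'e inequality on $\rho\le3$ covers the rest. By
(\ref{small}) and (\ref{H1}), the second term in (\ref{energy}) is $o(1)I$.

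On $\d M$ we have $|\hat K|\lesssim\eps|h_{zz}|\lesssim\eta\omega$, where
$\omega=\eps(1+\eps\rho)^{-2}+\rho^{-2}$. This weight obeys
$\omega\lesssim\rho^{-1}$ and
$w\omega+|\nabla\omega|+\omega|\Delta z|\lesssim\rho^{-2}$. Integrating the
divergence of $Z^{-3}\omega|V|^2\nabla z$ and using (\ref{H1}), we find
$\int_{\d M}\omega|V|^2\lesssim I$. So the third term in (\ref{energy}) is
also $o(1)I$.

For the first term, integrate the divergence of $Z^{-3}wv^2\nabla z$, a field
which vanishes on $\d M$:
\[
 4\int w^2\lambda^2v^2d\mu
 =\int\bigl(2wv\,\langle\nabla v,\nabla z\rangle+wv^2\Delta z\bigr)d\mu .
\]
Here $\langle\nabla v,\nabla z\rangle
=\langle\nabla_{\nabla z}V,\nabla z\rangle+\nabla^2z(V,\nabla z)$. By
(\ref{small}) and (\ref{H1}),
\[
 4\int w^2v^2d\mu\le2\int w|v||\nabla V|\,d\mu+o(1)I
 \le2\int w^2v^2d\mu+[\tfrac12+o(1)]I .
\]
Thus $\int w^2v^2d\mu\le[\frac14+o(1)]I$, and (\ref{energy}) gives
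$I\le[\frac34+o(1)]I$. For small $\eps$ this forces $I=0$, and $V=0$ by
(\ref{H1}). Hence $E=0$, which is item (a).

{\it Step 5: the global properties.} Outside a compact set, $g$ is uniformly
equivalent to the RS2 vacuum metric. This gives (b). Since $g$ is Einstein,
its curvature differs from the constant value $-\eps^2$ only by the Weyl
tensor $W$. In the flat zone
$|W|_g=Z^2|\hat W|_{\hg}\lesssim\eta Z^2\rho^{-2-\delta}$, which tends to
zero because $Z\le1+\eps\rho$. This gives (c). Item (d) follows from
(\ref{X}). $\Box$

\medskip
Near the horizon the reduced problem has analytic coefficients. So $g$ is
analytic there, up to the brane, by Morrey's theorem on analytic elliptic
boundary value problems \cite{Morrey}. Replacing one Cartesian coordinate on
$\R^2$ by an imaginary one gives a Kruskal extension through the horizon
which also solves Eqs.~(\ref{RS2}).

\section{The metric on the brane}\label{s4}

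\Theorem{Theorem 2}{For small $\eps$, the brane metric of the BH of Theorem 1
has the form (\ref{ds4}) on $r_h<r<\infty$, with $\kappa r_h=1+o(1)$. The
functions $A$ and $B$ are smooth and positive, have simple zeros at $r_h$,
and satisfy Eq.~(\ref{master}) and $4A+rA_r>0$. Their behaviour at infinity
and the mass are given by (\ref{asym}).}

The next three subsections prove this theorem.

\subsection{The generating function}

In the orthonormal frame of $\bg$, we have $A=\bar f(1+h_{\tau\tau})$ and
$r=\rho\,(1+h_{\perp\perp})^{1/2}$, where $\perp$ is a direction on $\Sp^2$.
For $\rho\ge2$ this gives $dr/d\rho=1+O(\eta)$, $A\ge3/4-O(\eta)$ and
$rA_r\ge-O(\eta)$.

For $\rho\le2$, let $l$ be the $\bg$-distance from the horizon. The functions
$A$ and $r$ are smooth and even in $l$, and they are $O(\eta)$-close in $C^2$
to $f$ and $\rho$. Since $f_l\asymp\rho_l\asymp l$, also
$A_l\asymp r_l\asymp l$. Thus $r$ is monotonic, $A_r>0$, and
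$A\asymp B\asymp r-r_h\asymp l^2$.

So $A$ has a simple zero and $4A+rA_r>0$ everywhere. Equation (\ref{master})
holds by the Gauss equation. The metric is therefore produced by Algorithm
(BH1) of Ref.~\cite{BDM}, applied to a smooth generating function. The
integration constant $C$ is positive because $B$ has a simple zero.

\subsection{Behaviour at infinity}

In this subsection $\eps$ is fixed and constants may depend on it. Components
are Cartesian, with $i,j$ referring to $x$. For $|x|>2\rho_0$, define the
average
\[
 U_{\mu\nu}(x)=2\eps\int_0^\infty Z^{-3}h_{\mu\nu}\,dz .
\]
By (\ref{X}), $\d_zh=O(Z\rho^{-11/4})$ and $\d^2h=O(\rho^{-11/4})$. So
$h_{\mu\nu}(x,0)-U_{\mu\nu}$ and its gradient are $O(|x|^{-11/4}\ln|x|)$.

By (\ref{Lmn}) and the proof of Lemma 1,
$Z^3\d_z(Z^{-3}\d_zh_{\mu\nu})+\Delta_xh_{\mu\nu}=O(\rho^{-7/2})$. By
(\ref{B1}), $\d_zh_{\mu\nu}=O(|h_{zz}|)=O(|x|^{-13/4})$ at $z=0$. Averaging,
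we get $\Delta_xU_{\mu\nu}=O(|x|^{-13/4})$. This source is integrable in
$\R^3$, and $U$ decays. Hence $U_{\mu\nu}$ is a constant matrix times $1/|x|$,
up to an error $O(|x|^{-5/4})$ with gradient $O(|x|^{-9/4})$. By symmetry,
the leading terms are
\[
 U_{\tau\tau}\approx-2m/|x|,\qquad U_{ij}\approx2m'\delta_{ij}/|x| .
\]
The average of the gauge condition $V^i=0$ is
\[
 \d_jU_{ij}-\tfrac12\d_i(U_{jj}+U_{\tau\tau})=O(|x|^{-5/2}),
\]
which forces $m'=m$. Passing to the area radius gives the expansions of $A$
and $B$ in (\ref{asym}). Thus the equality $\gamma=1$, known from linearized
theory \cite{GaT}, holds for these exact solutions.

\subsection{The mass}

Constants are again independent of $\eps$. For $\rho\ge2$, let
$\delta_{IJ}+k_{IJ}$ be the spatial part of $\hg$, where $I=(i,z)$. The
spatial part of $g$ has scalar curvature $-12\eps^2$. In terms of
$\delta_{IJ}+k_{IJ}$, this constraint reads
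${}^{(4)}\!R+6w\,{}^{(4)}\!\Delta z-12w^2(\lambda^2-1)=0$. Its linear part,
multiplied by $Z^{-3}$, is the flat divergence of
\begin{equation}
 J_I=Z^{-3}\bigl(\d_Jk_{IJ}-\d_Ik_{JJ}-3wk_{Iz}\bigr).
\end{equation}
The nonlinear terms are of the types listed in Lemma 1, together with
$w\,k\,\d_zk$. They are estimated in the same way, so
\[
 |\d_IJ_I|\lesssim Z^{-3}\rho^{-2}(\rho^{-2}+\eta\rho^{-\delta})^2 .
\]
On the brane $k_{iz}=0$, and (\ref{B1}) gives
$\d_zk_{ii}=-3\eps k_{zz}+O(\eps|k_{zz}||k|)$. The linear terms in $J_z$
therefore cancel, and
$|J_z|\lesssim\eta q\rho^{-1-\delta}(\rho^{-2}+\eta\rho^{-\delta})$.

Fix $\rho_1\ge2$. The integrals of these two bounds over $\rho>\rho_1$ add up
to $O(\rho_1^{-2}+\eta+\eta^2\eps^{-1/2})$, and
$\eta^2\eps^{-1/2}=\eps^{3/4}$. By the previous subsection, the flux of $J$
through the cylinder $|x|=L$ tends to $16\pi m/(2\eps)$ as $L\to\infty$. The
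terms with $k_{Iz}$ do not contribute to it, since their averages are
$O(L^{-11/4})$.

On the hemisphere $\rho=\rho_1$, the tensor $k_{IJ}$ tends to its
Schwarzschild value $(\rho^2-1)^{-1}\d_I\rho\,\d_J\rho$ as $\eps\to0$. The
flux there tends to $3\pi^2+O(\rho_1^{-2})$. Letting first $\eps\to0$ and
then $\rho_1\to\infty$, we conclude that $8\pi m/\eps\to3\pi^2$. Restoring
the units gives the last formula in (\ref{asym}) and completes the proof of
Theorem 2.

\subsection{Matter on the brane}

Let $\varrho(\rho)$ and $p(\rho)$ be the energy density and radial pressure
of brane matter, multiplied by the 5D gravitational constant $8\pi G_5$.
Define the tangential pressure by the conservation law,
\begin{equation}\label{cons}
 p_\perp=p+\frac{r}{2r_\rho}\Bigl[p_\rho+(\varrho+p)\frac{A_\rho}{2A}\Bigr].
\end{equation}
With ${\cal T}^\mu_\nu={\rm diag}(-\varrho,p,p_\perp,p_\perp)$, the junction
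condition becomes \cite{SMS}
\begin{equation}\label{junc}
 K_{\mu\nu}=-\eps g_{\mu\nu}
 -\tfrac12\bigl({\cal T}_{\mu\nu}-\tfrac13g_{\mu\nu}\tr{\cal T}\bigr).
\end{equation}

\Theorem{Theorem 3}{Let $\varrho$ and $p$ be arbitrary smooth functions
supported in $2<\rho<3$, with $C^{2,\alpha}$ norms at most $\eps^{5/8}$. Then
Theorems 1 and 2 hold with the junction condition (\ref{junc}), and with
Eq.~(\ref{master}) replaced by the trace equation containing this matter.}

\Proof The new term in ${\cal B}$ is supported in $2<\rho<3$ and depends
smoothly on the brane metric and its first derivatives. As a map from a small
ball of $X$ to $Y$, it has size and Lipschitz constant $O(\eta)$. So Step 2
is unchanged. By (\ref{cons}), $\cal T$ is conserved, so the Codazzi equation
still gives $E_{n\mu}=0$ in Step 3. The bound $|\hat K|\lesssim\eta\omega$ of
Step 4 persists. The remaining arguments use only $\|h\|_X\lesssim\eta$ and
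the vacuum equations for $\rho\ge3$, if we take $\rho_1\ge3$. $\Box$

\section{Concluding remarks}\label{s5}

The trace equation gives a large class of brane BH metrics with a local bulk.
We have shown that, for each sufficiently large surface gravity, at least one
member of this class has a complete vacuum bulk with a localized, regular
horizon. This proves the existence of small static RS2 BHs, in agreement with
the computations of Refs.~\cite{KTN,FW} and contrary to the suggestion of
Ref.~\cite{Yoshino}.

As $\eps\to0$, the brane metric tends to $A=B=1-r_h^2/r^2$. This is the
zero-mass BH of Example 2 in Ref.~\cite{BDM}. For $\eps>0$ the solutions have
the small positive mass (\ref{asym}), which is the value expected for a 5D
Schwarzschild BH with $G_4=G_5/\ell$. Since $\gamma=1$, they are not among
the non-Schwarzschild metrics with $A=1-2m/r$ of Ref.~\cite{CFM}.

The result has several limits. The proof gives no numerical value of $\eps_0$
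and no closed form for $A(r)$. It does not cover large BHs, and it does not
address uniqueness or stability. The curvature invariants tend to their
anti-de Sitter values at the Poincar\'e horizon, but we have not studied
extension through that horizon. Continuing the family to $r_h\gg\ell$ would
require bounds which do not rely on a small parameter.

\end{document}
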